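\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[$R$-equivalence on cubic surfaces]{$R$-equivalence on cubic surfaces over function fields of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cubic hypersurface of dimension at least $2$ over the
function field of a complex curve, or over $\mathbb{C}((t))$, has exactly
one $R$-equivalence class. This answers a question of Colliot-Th\'el\`ene
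for cubic surfaces and cubic threefolds. The main step is to show that
a variety of dimension $7$, which parametrizes square roots of line
bundles on genus $4$ curves in a cubic surface, is rationally connected.
\end{abstract}
\maketitle

\section{Introduction.}

Let $X$ be a projective scheme over a field $k$. Two points of $X(k)$
are directly linked if they are the images of $0$ and $\infty$ under
a $k$-morphism $\PP^{1}\rightarrow X$. The equivalence relation generated
in this way is Manin's $R$-equivalence \cite{Manin}.

Colliot-Th\'el\`ene asks in \cite[\S10]{CTsurvey} whether $X(k)/R$
is reduced to one element when $X$ is smooth and rationally connected
and $k$ is the function field of a complex curve, or $\mathbb{C}((t))$.
We answer this question for cubic hypersurfaces:

\begin{thm}\label{thm:main}
Let $\kappa$ be an algebraically closed field of characteristic $0$,
and let $k$ be the function field of a curve over $\kappa$, or the
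field $\kappa((t))$. For every cubic hypersurface $X\subset\PP_{k}^{n}$
with $n\geq3$, smooth or not, the set $X(k)/R$ has exactly one element.
\end{thm}

For smooth cubics with $n\geq5$ this is due to Madore \cite{Madore},
over any $C_{1}$ field. Pirutka \cite{Pirutka} treated complete intersections
of low degree by means of rational simple connectedness. Neither result
reaches cubic surfaces or cubic threefolds. Tian \cite{Tian} obtained
the case of smooth cubic surfaces over $\mathbb{C}((t))$ whose limit
in the GIT moduli space is stable. For del Pezzo surfaces of degree
$4$, one can use the rationality of universal torsors proved by Tschinkel
and Zhang \cite{TZ}, which is not known in degree $3$. The group $A_{0}(S)$
of degree $0$ zero-cycles modulo rational equivalence vanishes for a
smooth cubic surface $S$ over our fields \cite{CT83}. This does not
formally imply Theorem \ref{thm:main}: on a geometrically rational
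surface over a general field, $R$-equivalence can be strictly finer
than rational equivalence \cite{torsors}.

We first treat the Hilbert scheme $S^{[4]}$ of length $4$ subschemes
of $S$:

\begin{thm}\label{thm:hilb}
Let $S$ be a smooth cubic surface over a field $k$ of characteristic
$0$, with $S(k)$ Zariski dense. Two reduced subschemes of length $4$
of $S$ which are rationally equivalent define $R$-equivalent points
of $S^{[4]}$.
\end{thm}

The difficulty is to come back from $S^{[4]}$ to $S$. Let $H$ be
the hyperplane class and let $O\in S(k)$. A smooth curve $C\in|2H|$
has genus $4$ and $K_{C}=H|_{C}$. We denote by $\UU$ the variety
of triples $(C,P,L)$, where $C\in|2H|$ is smooth and contains $O$,
$P$ is a point of $C\setminus\{O\}$, and $L\in\Pic^{4}(C)$ satisfies
\[
L^{\otimes2}\simeq K_{C}(O+P).
\]
When $h^{0}(L)=1$, we denote by $Z$ the unique divisor of $|L|$.

\begin{thm}\label{thm:geom}
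Let $(S,O)$ be a general pointed cubic surface in characteristic $0$.
The variety $\UU$ is smooth and geometrically irreducible of dimension
$9$, and:\\
A) The rational map $\UU\dashrightarrow S^{[4]}$, $(C,P,L)\mapsto Z$,
makes $\UU$ birational to $S^{[4]}\times\PP^{1}$ over $S^{[4]}$.\\
B) The general fiber of $\UU\rightarrow S$, $(C,P,L)\mapsto P$, is
rationally connected.
\end{thm}

By B) and the theorem of Graber, Harris and Starr \cite{GHS}, general
rational points of $S$ lift to $\UU$. By A) and Theorem \ref{thm:hilb},
the lifts are $R$-equivalent. Theorem \ref{thm:main} then follows
by specialization.

The proof of Theorem \ref{thm:hilb} is modelled on Coray's way of
moving zero-cycles on curves \cite{Coray}, as developed in \cite{CT20}.
Part A) rests on the nets of quadrics through four double points which
Alexeev and Schreieder \cite{AS} used to prove the Cassels--Swinnerton-Dyer
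conjecture for cubic surfaces. For part B), we use symmetric determinantal
representations, in the manner of Dixon and Beauville \cite{Beauville},
and we show that the fiber is birational to a Fano variety with klt
singularities.

All fields have characteristic $0$. A variety is called rationally
connected if it is geometrically integral and its smooth projective
models are geometrically rationally connected.

\section{$R$-equivalence on Hilbert schemes of points.}

In this section we prove Theorem \ref{thm:hilb}. We use the birational
invariance of $R$-equivalence in the following form:

\begin{lem}\label{lem:KS}
(\cite{KS}, Theorems 1.7.2 and 6.6.3). There is a functor $X\mapsto\pi(X)$
from smooth $k$-varieties to sets, with natural maps $X(k)\rightarrow\pi(X)$,
such that:\\
a) $\pi(X)=X(k)/R$ if $X$ is projective.\\
b) A dominant morphism $X\rightarrow Y$ with $k(X)$ purely transcendental
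over $k(Y)$ induces a bijection $\pi(X)\rightarrow\pi(Y)$.
\end{lem}

Part b) applies to open immersions. Hence rational maps act on $\pi$,
compatibly with composition whenever the composite is defined. For a
smooth scheme with several components, we take the disjoint union.

The addition maps $S^{[a]}\times S^{[b]}\dashrightarrow S^{[a+b]}$
turn $\coprod_{n}\pi(S^{[n]})$ into a commutative monoid. A closed
point $y$ of $S$, regarded as a reduced subscheme, has a class $\langle y\rangle$
in this monoid. We extend the notation additively to effective zero-cycles.
If $z$ is reduced, then $\langle z\rangle$ is the class of the subscheme
$z$.

\begin{lem}\label{lem:curves}
Let $C$ be a smooth projective integral curve and let $f:C\rightarrow S$
be birational onto its image. If $D$ and $D'$ are linearly equivalent
effective divisors on $C$, then $\langle f_{*}D\rangle=\langle f_{*}D'\rangle$.
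\end{lem}

\begin{proof}
Let $n=\deg D$. The points $D,D'$ of the symmetric power $C^{(n)}$
are $R$-equivalent. So it is enough to show that $C^{(n)}\dashrightarrow S^{[n]}$
sends the class of $D$ to $\langle f_{*}D\rangle$. These maps commute
with addition, so we may assume that $D$ is a closed point $x$, with
residue field $k_{1}$. Let $y=f(x)$.

Write $\mathrm{Res}$ for the Weil restriction from $k_{1}$ to $k$.
The two composites
\[
\mathrm{Res}(C_{k_{1}})\rightarrow C^{(n)}\dashrightarrow S^{[n]},\qquad
\mathrm{Res}(C_{k_{1}})\rightarrow\mathrm{Res}(S_{k_{1}})\dashrightarrow S^{[n]}
\]
are equal. Thus the image of the class of $x$ depends only on the point
of $S(k_{1})$ defined by $x$. We can therefore compute it on a smooth
curve $C'\subset S$ through $y$. The corresponding point of $C'^{(n)}$
is the divisor $[k_{1}:k(y)]\,y$. By additivity, its image is
$[k_{1}:k(y)]\langle y\rangle=\langle f_{*}x\rangle$.
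\end{proof}

\begin{lem}\label{lem:cancel}
Let $n\geq4$. For $O\in S(k)$ in a dense open subset of $S$, addition
of $\langle O\rangle$ is a bijection $\pi(S^{[n]})\rightarrow\pi(S^{[n+1]})$.
\end{lem}

\begin{proof}
We first choose, on $S$ or on a blow-up of $S$, a linear system of
dimension at least $n+2$ whose general member is smooth and geometrically
connected of genus $g\leq n$. Put $g_{l}=\frac{3}{2}l(l-1)+1$, so
that $g_{2}=4$ and $g_{l+1}=g_{l}+3l$.

If $g_{l}\leq n\leq g_{l+1}-3$, we take $|lH|$, which has genus $g_{l}$
and dimension $g_{l+1}-1$. Otherwise $n\in\{g_{l}-2,g_{l}-1\}$ with
$l\geq3$. We then blow up two general $k$-points and obtain a del
Pezzo surface of degree $1$, with canonical class $K$. The system
$|(l-2)H-2K|$ is big and base point free. It has genus $g_{l}-2$ and
dimension $g_{l}+3l-7\geq n+2$.

For $O$ general, let $\mathcal{C}\rightarrow B$ be the family of smooth
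members through $O$; we have $\dim B\geq n+1$. For $m\in\{n,n+1\}$,
the relative symmetric power has two maps
\[
\mathcal{C}^{(m)}\dashrightarrow S^{[m]},\qquad
\mathcal{C}^{(m)}\rightarrow\Pic^{m}(\mathcal{C}/B).
\]
Since $m\leq\dim B$, $m$ general points of a member impose independent
conditions on $B$. Hence the first map is dominant, and its generic
fiber is open in a projective space. The generic fiber of the second
map is a projective space, because $m\geq g$ and the section $O$ provides
a Poincar\'e bundle. So both maps are bijective on $\pi$. They commute
with addition of $O$, which is an isomorphism from $\Pic^{n}$ to
$\Pic^{n+1}$.
\end{proof}

We now prove Theorem \ref{thm:hilb}. Let $z,z'$ be the two subschemes.
By the definition of rational equivalence and Lemma \ref{lem:curves},
there is an effective zero-cycle $a$ such that
$\langle z\rangle+\langle a\rangle=\langle z'\rangle+\langle a\rangle$.

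Choose a smooth curve $C\in|lH|$, $l\geq2$, containing the support
of $a$. For $m$ large there is an effective divisor $b$ on $C$ with
$a+b\in|mH|_{C}|$. Let $O_{1},O_{2}\in S(k)$ be general, let $O_{3}$
be the third point of $S$ on the line joining them, and let $\Gamma$
be a smooth plane section through these points. Lemma \ref{lem:curves},
applied to $C$ and then to $\Gamma$, gives
\[
\langle a+b\rangle=m\langle C\cdot\Gamma\rangle=ml\langle O_{1}+O_{2}+O_{3}\rangle.
\]
The integer $ml$ does not depend on the $O_{i}$, so we may choose
these points in the finitely many open sets of Lemma \ref{lem:cancel}
that are needed to cancel them one at a time. We obtain
$\langle z\rangle=\langle z'\rangle$.\qed

\section{Square roots on genus $4$ curves, symmetric matrices.}

This section contains the proof of Theorem \ref{thm:geom}.

\subsection{The variety $\UU$ and nets of quadrics.}

\begin{lem}\label{lem:irr}
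The variety $\UU$ is smooth and geometrically irreducible of dimension
$9$. The general fiber of $\UU\rightarrow S$ is geometrically irreducible,
and $h^{0}(L(-O))=0$ at a general point of $\UU$.
\end{lem}

\begin{proof}
We may assume $k$ algebraically closed. The variety $\mathcal{B}$
of pairs $(C,P)$ is open in a $\PP^{7}$-bundle over $S\setminus\{O\}$,
and it surjects onto $S\setminus\{O\}$ by Bertini's theorem. The map
$\UU\rightarrow\mathcal{B}$ is finite \'etale of degree $2^{8}$.

Fix $C$, and let $\widetilde{C}$ be the curve of pairs $(P,L)$, where
we now allow $P=O$. It is the pull-back of multiplication by $2$ under
an Abel--Jacobi embedding, hence it is connected. Thus $\UU$ is irreducible.
Over $P=O$, the bundles $L(-O)$ are all the theta characteristics
of $C$. One of them has no section, since the theta constants do not
all vanish. By semicontinuity, $h^{0}(L(-O))=0$ at a general point.

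Let $S'$ be the normalization of $S\setminus\{O\}$ in the algebraic
closure of $k(S)$ in $k(\UU)$. Then $\mathcal{B}\times_{S}S'$ is a
normal intermediate cover of $\UU\rightarrow\mathcal{B}$, so it is
\'etale over $\mathcal{B}$. By faithful flatness, $S'$ is \'etale
over $S\setminus\{O\}$, which is simply connected. Hence $k(S')=k(S)$,
and the general fiber is irreducible.
\end{proof}

We turn to part A). Let $Z\subset S$ consist of four points spanning
$\PP^{3}$, and put
\[
\Lambda_{Z}=\ker\left(H^{0}(\OO_{S}(2)\otimes\OO_{S}/I_{Z}^{2})^{*}\rightarrow H^{0}(\OO_{S}(2))^{*}\right).
\]
Over $\bar{k}$, take for $Z$ the coordinate points $e_{0},\dots,e_{3}$.
Let $F$ be the equation of $S$ and let $a_{ij}$ be the coefficient
of $x_{i}^{2}x_{j}$ in $F$. By evaluating on the monomials $x_{i}^{2}$
and $x_{i}x_{j}$, we identify $\Lambda_{Z}$ with the space of skew-symmetric
matrices $u=(u_{ij})$ such that
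\begin{equation}\label{eq:tangent}
\sum_{j\neq i}a_{ij}u_{ij}=0,\qquad i=0,\dots,3.
\end{equation}
Row $i$ of $u$ is a tangent vector to $S$ at $e_{i}$. If all $u_{ij}$
with $i\neq j$ are nonzero, these vectors define a subscheme $Z_{u}$
of length $8$. A quadric $\sum_{i<j}b_{ij}x_{i}x_{j}$ contains $Z_{u}$
if and only if $\sum_{j}b_{ij}u_{ij}=0$ for each $i$, where $b_{ji}=b_{ij}$.
The only relation between these four conditions is that their sum is
zero. Thus $Z_{u}$ lies on a net of quadrics $\langle q_{1},q_{2},q_{3}\rangle$,
and $Z_{u}$ determines $u$ up to a scalar.

\begin{lem}\label{lem:AS}
(\cite{AS}, \S4.2). For a general skew-symmetric matrix $u$, the scheme
$Z_{u}$ is the complete intersection $\{q_{1}=q_{2}=q_{3}=0\}$.
\end{lem}

For such $u$, the cubics containing $Z_{u}$ are written uniquely as
\[
F=m_{1}q_{1}+m_{2}q_{2}+m_{3}q_{3}
\]
with linear forms $m_{j}$. The pairs $(u,F)$ form an irreducible variety
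of dimension $6+12=18$. For a general pair, each row of $(a_{ij})$
is a general solution of the corresponding equation (\ref{eq:tangent}).
So the $a_{ij}$ are nonzero and $a_{01}a_{12}a_{20}\neq a_{10}a_{21}a_{02}$.
A relation $(t_{i})$ between the equations (\ref{eq:tangent}) satisfies
$t_{i}a_{ij}=t_{j}a_{ji}$, and is therefore zero. Hence $\dim\Lambda_{Z}=2$,
and the pairs $(u,F)$ dominate the $16$-dimensional space of cubics
through $Z$.

It follows that, for $S$ general, the spaces $\Lambda_{Z}$ form a
rank $2$ vector bundle $\Lambda$ on a dense open subset of $S^{[4]}$,
defined over $k$, and that Lemma \ref{lem:AS} applies at a general
point of $\PP(\Lambda)$.

Given $(Z,u)$ and $O$, choose the basis of the net so that
$m_{2}(O)=m_{3}(O)=0$. Consider the following open conditions:
$m_{1}(O)\neq0$, the curve $C=S\cap\{q_{1}=0\}$ is smooth, and
$\{m_{2}=m_{3}=q_{1}=0\}$ consists of two distinct points $O,P$.
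They hold for a general triple $(u,F,O)$. Indeed the triples form an
irreducible variety, and we get an example by choosing the $q_{j}$
general in the net, the $m_{j}$ general, and $O$ in $\{m_{2}=m_{3}=q_{1}=0\}$.
Here smoothness follows from Bertini's theorem, the base scheme $Z_{u}$
being curvilinear.

The quadric $q_{1}$ is proportional to $\sum m_{j}(O)q_{j}$, so $C$
and $P$ do not depend on the basis. On $C$ we have $q_{2}/q_{3}=-m_{3}/m_{2}$.
The pencil $\langle q_{2},q_{3}\rangle$ has base divisor $Z_{u}=2Z$,
and the pencil $\langle m_{2},m_{3}\rangle$ has base divisor $O+P$.
Therefore $2H-2Z\sim H-O-P$ on $C$, that is
\[
2Z\sim K_{C}+O+P.
\]
We obtain a rational map $\PP(\Lambda)\dashrightarrow\UU$,
$(Z,u)\mapsto(C,P,\OO_{C}(Z))$, defined over $k$. As $Z$ spans $\PP^{3}$,
we have $h^{0}(\OO_{C}(Z))=1$. So the image point determines $Z$, then
$Z_{u}=2Z$, then $u$ up to a scalar. Both varieties are geometrically
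irreducible of dimension $9$, hence the map is birational. This proves
part A).

\subsection{A Fano variety of symmetric matrices.}\label{sub:fano}

Until the end of this section, $k$ is algebraically closed. Let $O,P\in S$
be such that the blow-up $\Sigma$ of $S$ at $O$ and $P$ is a del
Pezzo surface of degree $1$. Let $K$ be its canonical class and let
$E_{O},E_{P}$ be the exceptional curves.

Choose a contraction $S\rightarrow\PP^{2}$ of six lines $E_{1},\dots,E_{6}$,
and let $\ell$ be the class of a line of $\PP^{2}$. Let $E_{7}\subset\Sigma$
be the $(-1)$-curve of class $\ell-E_{O}-E_{P}$. Contracting $E_{1},\dots,E_{7}$
gives a smooth quadric $Y\subset\PP^{3}$ with seven points $p_{1},\dots,p_{7}$.
Its rulings are $f_{1}=\ell-E_{O}$ and $f_{2}=\ell-E_{P}$. With $h=f_{1}+f_{2}$,
we have $\ell=h-E_{7}$ and
\[
D:=2H-E_{O}-E_{P}=5h-2(E_{1}+\dots+E_{6})-4E_{7},\qquad D^{2}=10,\quad-KD=4.
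\]

The base point of $|-K|$ lies on no $(-1)$-curve. Hence the quadrics
through $p_{1},\dots,p_{7}$ form a net $\mathcal{N}$ whose base scheme
consists of eight distinct points $p_{1},\dots,p_{8}$. We represent
them by vectors of $k^{4}$. By the Cayley--Bacharach theorem, there
is a relation $\sum_{i=1}^{8}\mu_{i}\,p_{i}\otimes p_{i}=0$ with all
$\mu_{i}\neq0$. Let $c_{i}$ be the image of $\mu_{i}p_{i}$ in
$k^{4}/kp_{8}=k^{3}$. Then
\begin{equation}\label{eq:gale}
\sum_{i=1}^{7}c_{i}\otimes p_{i}=0,
\end{equation}
and the three components of (\ref{eq:gale}) form a basis of the linear
relations between $p_{1},\dots,p_{7}$. This is the classical association
of point sets.

Let $v=(w;d_{1},\dots,d_{7})$ be a vector of nonnegative integers.
Put $W=k^{w}$, and let $V_{i}=k^{d_{i}}$ carry the standard quadratic
form. We denote by $X_{v}$ the scheme of tuples $N=(N_{i}:W\rightarrow V_{i})$
of linear maps such that
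\[
\Phi(N):=\sum_{i=1}^{7}c_{i}\otimes N_{i}^{t}N_{i}=0\quad\text{in }k^{3}\otimes\Sym^{2}W^{*}.
\]
The group $G_{v}=GL(W)\times\prod O(V_{i})$ acts on $X_{v}$, and
$-1=(-1,\dots,-1)$ acts trivially. By (\ref{eq:gale}), the equation
$\Phi(N)=0$ says that there is a symmetric $w\times w$ matrix $A$
of linear forms on $\PP^{3}$, necessarily unique, with
\[
A(p_{i})=N_{i}^{t}N_{i},\qquad i=1,\dots,7.
\]
Let $X_{v}^{0}$ be the open subset where the form $\det A$ is not
zero; for $w=0$ we set $\det A=1$. Put
\[
D_{v}=wh-\sum_{i=1}^{7}(w-d_{i})E_{i}.
\]
The map $v\mapsto D_{v}$ is additive and injective. The form $\det A$
has multiplicity at least $w-d_{i}$ at $p_{i}$. So, unless it vanishes
on $Y$, it defines a member of $|D_{v}|$. The blow-up of a general
quadric of $\mathcal{N}$ at $p_{1},\dots,p_{7}$ is again a del Pezzo
surface. Using such a quadric in place of $Y$, we get
\begin{equation}\label{eq:positive}
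-KD_{v}\geq1\quad\text{if }v\neq0\text{ and }X_{v}^{0}\neq\emptyset.
\end{equation}

When $v=(5;3,3,3,3,3,3,1)$, we have $D_{v}=D$, and we write simply
$X,X^{0},G$. In this paragraph we prove:

\begin{prop}\label{prop:fano}
There is a good quotient $M=X^{0}/\!\!/G$, and it is normal and projective.
Let $M^{s}\subset M$ be the open set of closed orbits with stabilizer
$\{\pm1\}$. Every component of $M$ which meets $M^{s}$ is a klt Fano
variety of dimension $7$. In particular it is rationally connected.
\end{prop}

We need three lemmas.

\begin{lem}\label{lem:smooth}
For every $v$, the map $\Phi$ is smooth along $X_{v}^{0}$. Hence $X_{v}^{0}$
is smooth and, if it is not empty, of pure dimension $\dim G_{v}+\delta(v)$,
where
\[
\delta(v)=\tfrac{1}{2}D_{v}(D_{v}-K).
\]
\end{lem}

\begin{proof}
A linear form on $k^{3}\otimes\Sym^{2}W^{*}$ is the same thing as a
symmetric matrix $T:W^{*}\rightarrow W$ of linear forms on $\PP^{3}$
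with $T(p_{8})=0$. Suppose that it vanishes on the image of $d\Phi$
at $N\in X_{v}^{0}$. Then $N_{i}T(p_{i})=0$ for $i\leq7$, so the
entries of $AT$ belong to $\mathcal{N}$. We must show that $T=0$.

For a basis $q_{1},q_{2},q_{3}$ of $\mathcal{N}$, write $AT=\sum q_{j}\beta_{j}$
with constant matrices $\beta_{j}$. Then $TA=\sum q_{j}\beta_{j}^{t}$.
Computing $ATA$ in two ways gives $\sum q_{j}(\beta_{j}A-A\beta_{j}^{t})=0$.
The $q_{j}$ have no linear syzygy, so
\[
\beta_{j}A=A\beta_{j}^{t}.
\]

Take the basis general, and let $\Gamma$ be the smooth quartic curve
$\{q_{1}=q_{2}=0\}$. It is not contained in $\{\det A=0\}$. We claim
that every irreducible factor $\varphi$ of $\det A$ with $\varphi(p_{8})\neq0$
vanishes at some point of $\Gamma\setminus\{p_{1},\dots,p_{8}\}$.
Indeed, consider the del Pezzo surface obtained by blowing up $\{q_{1}=0\}$
at $p_{1},\dots,p_{7}$. The strict transform of $\{\varphi=q_{1}=0\}$
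has positive anticanonical degree and avoids the base point. So it meets
a general anticanonical curve outside the exceptional curves.

Let $\beta=\beta_{3}$ have rank $\rho$. Put $U=\operatorname{im}\beta^{t}\subset W$
and $U'=\operatorname{im}\beta\subset W^{*}$. Then $A$ maps $U$ to
$U'$, and the determinant $\alpha$ of this restriction is a form of
degree $\rho$ dividing $\det A$. On $\Gamma$ we have $AT=q_{3}\beta$,
and $A$ is generically invertible, so $T|_{\Gamma}$ takes values in
$U$. Restrict $T|_{\Gamma}$ to a complement of $\ker\beta$, and let
$\tau$ be the determinant of the resulting map to $U$. Up to a nonzero
constant,
\[
\alpha\tau=q_{3}^{\rho}\quad\text{on }\Gamma.
\]
Now $q_{3}|_{\Gamma}$ has simple zeros at $p_{1},\dots,p_{8}$ and no
other zero, while $\tau$ vanishes to order at least $\rho$ at $p_{8}$.
Hence $\alpha|_{\Gamma}$ can vanish only at $p_{1},\dots,p_{7}$. By
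the claim, $\alpha$ is constant, so $\beta_{3}=0$.

Since the basis is general, the same argument gives $\beta_{1}=\beta_{2}=0$.
Thus $AT=0$ and $T=0$. Finally
\[
\dim X_{v}^{0}-\dim G_{v}=w\sum d_{i}-\tfrac{3}{2}w(w+1)-w^{2}-\sum\binom{d_{i}}{2}=\delta(v).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:unstable}
If $N\in X$ and $\det A=0$, then all homogeneous polynomials of positive
degree which are invariant under $SL(W)\times\prod O(V_{i})$ vanish
at $N$.
\end{lem}

\begin{proof}
The invariants of $\prod O(V_{i})$ are polynomials in the entries of
the $N_{i}^{t}N_{i}$, hence in the coefficients of $A$. So it suffices
to find a one-parameter subgroup of $SL(W)$ which drives $A$ to $0$.
Suppose that there are subspaces $U\subset U'\subset W$ with
\begin{equation}\label{eq:flag}
\dim U+\dim U'=6,\qquad A(p)(U,U')=0\ \text{ for all }p.
\end{equation}
Give the weights $4,-1,-6$ to $U$, $U'/U$, $W/U'$. They add up to
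zero on $W$, and every nonzero entry of $A$ has negative weight, as
required.

Let us find such subspaces. Let $r\leq4$ be the generic rank of $A$.
If $A(p)$ has rank $r$, then $\ker A(p)$ is isotropic for every $A(p')$:
to see this, differentiate $Ay=0$ for a local section $y$ of the kernel,
and multiply by $y^{t}$. A $3$-dimensional subspace $U=U'$ which
is isotropic for all the $A(p')$ satisfies (\ref{eq:flag}). So does
a common kernel line $U$, with $U'=W$. This settles the case $r\leq2$.

For $r\in\{3,4\}$, the symmetric matrix $\bigwedge^{r}A$ has generic
rank $1$. Write it as $g\,\omega\omega^{t}$, where $g$ is a form and
$\omega$ is a vector of forms of degree $d\leq r/2$ without common
factor. For $p$ general, $\omega(p)$ is the Pl\"ucker vector of $\ker A(p)$.

If $r=3$, then $d\leq1$, and the kernels are dense in a linear subspace
of the Grassmannian $Gr(2,W)$. They therefore contain a common line
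or sweep out a $3$-dimensional subspace, and we are done.

Suppose that $r=4$ and $d=2$, so that $g$ is constant. The matrix
$\bigwedge^{4}A$ vanishes at $p_{1},\dots,p_{6}$, and to order at
least $3$ at $p_{7}$. So the entries of $\omega$ are quadrics through
$p_{1},\dots,p_{6}$ which are singular at $p_{7}$. This is impossible,
because $2\ell-E_{1}-\dots-E_{6}$ is not effective.

If $r=4$ and $d\leq1$, the kernels sweep out a subspace $U_{0}$,
isotropic for all the $A(p)$. Only the case $\dim U_{0}=2$ remains.
The maps $A(p):U_{0}\rightarrow W^{*}$ then form a linear space of
maps of rank at most $1$. Either they have a common kernel line, or
their images lie in a common line. In the second case, we take $U=U_{0}$,
and for $U'$ the annihilator of that line.
\end{proof}

By Lemma \ref{lem:unstable}, $X^{0}$ is the semistable locus of the
cone $X$. The good quotient
\[
M=\operatorname{Proj}k[X]^{SL(W)\times\prod O(V_{i})}=X^{0}/\!\!/G
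\]
is projective, and it is normal by Lemma \ref{lem:smooth}. The coefficients
of $\det A$ are invariants without common zero on $M$, so they define
a finite morphism
\[
\theta:M\rightarrow|\OO_{\PP^{3}}(5)|.
\]

\begin{lem}\label{lem:split}
Let $N\in X^{0}$ have a closed orbit and a stabilizer different from
$\{\pm1\}$. Then $N=N'\oplus N''$, with $N'\in X_{v'}^{0}$, $N''\in X_{v''}^{0}$
and $v',v''\neq0$. Moreover $\dim(M\setminus M^{s})\leq4$.
\end{lem}

\begin{proof}
The stabilizer is reductive. It is the product of $\{\pm1\}$ and of
the subgroup $G_{0}\neq1$ which acts trivially on the line $V_{7}$.
Decompose $W$ and each $V_{i}$ into the $G_{0}$-invariants and the
sum of the other isotypic components. For the $V_{i}$ these sums are
orthogonal. This gives $N=N'\oplus N''$, with $d'_{7}=1$, $d''_{7}=0$
and $v''\neq0$. We have $\det A=\det A'\det A''$.

An automorphism of $N'$ which is trivial on $V_{7}$ extends by the
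identity to an element of $G_{0}$, so it is trivial. Hence $N'$ has
finite stabilizer. By Lemma \ref{lem:smooth}, the forms $\det A'$
which occur for a given $v'$ depend, up to scalars, on at most $\delta(v')$
parameters.

As $d''_{7}=0$, we have $A''(p_{7})=0$. Thus $D''=D_{v''}$ is the
pull-back of a class on $S$, and $\det A''$ is the equation of the
cone over a plane curve, which corresponds to a member of $|D''|$ on
$S$. Let $e=HD''=-KD''$. By (\ref{eq:positive}) we have $1\leq e\leq3$.
Moreover $DD''=2e$, and $D''^{2}\leq e^{2}/3$ by the Hodge index theorem.
So
\[
\delta(v')=7-2e+\tfrac{1}{2}(D''^{2}-e)
\]
is at most $4,2,1$ for $e=1,2,3$ respectively. A complete linear system
of degree $1,2,3$ on a smooth cubic surface has dimension at most $0,1,3$
respectively. Therefore $\theta(M\setminus M^{s})$ has dimension at
most $4$, and $\theta$ is finite.
\end{proof}

We can now prove Proposition \ref{prop:fano}. By Luna's slice theorem,
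$X^{0}\rightarrow M$ is a principal $G/\{\pm1\}$-bundle over $M^{s}$.
Hence $M^{s}$ is smooth of dimension $\frac{1}{2}D(D-K)=7$. Let $M_{0}$
be a component of $M$ which meets $M^{s}$. By Lemma \ref{lem:split},
$M_{0}\setminus M^{s}$ has codimension at least $3$.

The variety $X^{0}$ is cut out transversally by $45$ quadrics in an
open subset of a vector space of dimension $95$. The residue form $\eta=dN/d\Phi$
is a nowhere vanishing volume form on $X^{0}$. It is semi-invariant
under $G$, and homogeneous of degree $95-2\cdot45=5$ in $N$. The
characters of $GL(W)$ are determined by their restrictions to the scalars,
and those of $\prod O(V_{i})$ have order at most $2$. So $\eta^{\otimes2}$
transforms by the same character as the coefficients of $\det A$, which
have degree $10$ in $N$.

For such a coefficient $f$, the form $\eta^{\otimes2}/f$ is invariant.
The adjoint representation of $G$ has determinant $\pm1$, so this
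form descends to a generator of $\omega_{M^{s}}^{\otimes2}$ on $\{f\neq0\}$.
It follows that
\[
\OO_{M_{0}}(-2K_{M_{0}})\simeq\theta^{*}\OO(1)|_{M_{0}}.
\]
Thus $-K_{M_{0}}$ is $\mathbb{Q}$-Cartier and ample. A reductive quotient
of a smooth affine variety is of klt type \cite{BGLM}. Since $K_{M_{0}}$
is $\mathbb{Q}$-Cartier, $M_{0}$ is klt. Finally, a klt Fano variety
is rationally connected \cite{Zhang}.\qed

\subsection{The fibers of $\UU\rightarrow S$.}

We prove part B). Let $P$ be general. The surface $\Sigma$ is then
a del Pezzo surface. By Lemma \ref{lem:irr}, the fiber $\UU_{P}$ is
irreducible of dimension $7$, and its general point $(C,P,L)$ satisfies
$h^{0}(L(-O))=0$.

Regard $C$ as a member of $|D|$ on $\Sigma$. Let $\nu:C\rightarrow Y$
be the natural map, and put $\GG=\nu_{*}(L(E_{7}))$. Then
\[
\GG(-f_{2})=\nu_{*}(L(-O)),\qquad\GG(-f_{1})=\nu_{*}(L(-P)).
\]
The bundles $L(-O)$ and $L(-P)$ have degree $3$ and are Serre dual
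to each other. Hence these two sheaves have no cohomology. It follows
that $H^{0}(\GG(-h))=H^{1}(\GG)=0$ and $h^{1}(\GG(-h))=h^{0}(\GG)=5$.
Beilinson's spectral sequence on $Y=\PP^{1}\times\PP^{1}$ gives a resolution
\begin{equation}\label{eq:res}
0\rightarrow\OO_{Y}(-h)^{5}\xrightarrow{A}\OO_{Y}^{5}\rightarrow\GG\rightarrow0,
\end{equation}
where $A$ is a matrix of linear forms on $\PP^{3}$.

We make $A$ symmetric by the argument of \cite{Beauville}. Since
$L(E_{7})^{\otimes2}\simeq K_{C}(h)$, duality for the finite map $\nu$
gives $\GG\simeq\mathcal{E}xt^{1}(\GG,\OO_{Y}(-h))$, which is the cokernel
of $A^{t}$. Morphisms between these cokernels lift uniquely to the
resolutions. So there are invertible constant matrices $\beta,\gamma$
with $\gamma A=A^{t}\beta$, and the pair is unique up to a scalar because
$\operatorname{End}(\GG)=k$. Transposing shows that $\gamma^{t}=\pm\beta$.
Thus $\gamma A$ is symmetric or skew-symmetric. It has odd size and
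nonzero determinant, so it is symmetric. We replace $A$ by $\gamma A$.

The fiber of $\GG$ at $p_{i}$ has dimension $CE_{i}$. Hence $A(p_{i})$
has rank $3$ for $i\leq6$ and rank $1$ for $i=7$. Writing $A(p_{i})=N_{i}^{t}N_{i}$,
we obtain a point $N\in X^{0}$ whose $G$-orbit depends only on $(C,L)$.
The member of $|D|$ defined by $\det A$ is $C$.

The closed orbit in the closure of $GN$ has the same image under $\theta$.
If its stabilizer were not $\{\pm1\}$, Lemma \ref{lem:split} would
write $C$ as a sum of two nonzero effective divisors, which is absurd.
So this closed orbit has maximal dimension and equals $GN$. Thus $N$
defines a point of $M^{s}$.

Applied to the geometric generic point of $\UU_{P}$, this construction
gives a Galois invariant point, that is, a rational map $\UU_{P}\dashrightarrow M^{s}$.
It is generically injective, because the orbit of $N$ determines $\GG$
by (\ref{eq:res}), and $\GG$ determines $(C,L)$. Both varieties have
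dimension $7$. So $\UU_{P}$ is birational to a component of $M$ which
meets $M^{s}$, and it is rationally connected by Proposition \ref{prop:fano}.
This completes the proof of Theorem \ref{thm:geom}.\qed

\section{$R$-equivalence on cubic hypersurfaces.}

We first work with general surfaces, over a field of the following kind:

\begin{condition}\label{hyp}
The field $k$ has characteristic $0$, and $k$-points are Zariski dense
on every rationally connected $k$-variety.
\end{condition}

Applying this to Weil restrictions of Severi--Brauer varieties, we
see that the finite extensions of $k$ have trivial Brauer group. So
$k$ has cohomological dimension at most $1$. We use the following results:

\begin{lem}\label{lem:known}
a) (\cite{GHS}; \cite{KollarBook}, IV.6.10; \cite{CTsurvey}, \S7).
The fields of Theorem \ref{thm:main} satisfy Hypothesis \ref{hyp}.\\
b) (\cite{CT83}, Theorem A). A smooth projective geometrically rational
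surface $S$ over a field of cohomological dimension at most $1$ has
$A_{0}(S)=0$.\\
c) (\cite{KollarSpec}). Let $\mathcal{X}$ be a projective scheme over
$k[[s]]$. Two $R$-equivalent points of $\mathcal{X}(k((s)))$ specialize
to $R$-equivalent points of the special fiber.
\end{lem}

Let $\mathcal{T}$ be the irreducible $\mathbb{Q}$-variety of triples
$(S,O,P)$ formed by a smooth cubic surface in $\PP^{3}$ and two distinct
points on it. Let $\UU^{0}\subset\UU$ be the open subset where $h^{0}(L)=1$
and $Z$ is reduced. By Theorem \ref{thm:geom}, there is a dense open
subset $\Omega\subset\mathcal{T}$ such that, for $(S,O,P)\in\Omega$,
assertion A) holds for $(S,O)$, and the fiber of $\UU^{0}$ over $P$
is nonempty and rationally connected. We may take $\Omega$ invariant
under $PGL_{4}$. Let $\Omega'$ be its image in the variety of pairs
$(S,P)$; it is a dense open subset.

\begin{prop}\label{prop:general}
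Suppose that $k$ satisfies Hypothesis \ref{hyp}. Let $S$ be a smooth
cubic surface over $k$, and let $P_{1},P_{2}\in S(k)$ be such that
$(S,P_{1})$ and $(S,P_{2})$ belong to $\Omega'$. Then $P_{1}$ and
$P_{2}$ are $R$-equivalent.
\end{prop}

\begin{proof}
As $S(k)$ is dense, there is a point $O\in S(k)$ with $(S,O,P_{i})\in\Omega$
for $i=1,2$. By Hypothesis \ref{hyp}, $P_{i}$ lifts to a point $u_{i}\in\UU^{0}(k)$.
The corresponding subschemes $Z_{1},Z_{2}$ are rationally equivalent
by Lemma \ref{lem:known} b). By Theorem \ref{thm:hilb}, they have
the same class in $\pi(S^{[4]})$. By A) and Lemma \ref{lem:KS}, the
map $\pi(\UU^{0})\rightarrow\pi(S^{[4]})$ is bijective. Hence $u_{1}$
and $u_{2}$ have the same class in $\pi(\UU^{0})$, and $P_{1}$ and
$P_{2}$ have the same class in $\pi(S)=S(k)/R$.
\end{proof}

\begin{lem}\label{lem:puiseux}
Let $k$ be as in Theorem \ref{thm:main}. There is a field $k'$ which
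satisfies Hypothesis \ref{hyp}, with
\[
k(s)\subset k'\subset\bigcup_{m\geq1}k((s^{1/m})).
\]
\end{lem}

\begin{proof}
If $k=\kappa(B)$ for a curve $B$, take $k'=\kappa'(B)$, where $\kappa'$
is the algebraically closed field $\bigcup_{m}\kappa((s^{1/m}))$.

If $k=\kappa((t))$, take $k'=\bigcup_{m}k((s^{1/m}))$. This field is
henselian, with residue field $\kappa$ and value group the lexicographic
product $\mathbb{Q}\times\mathbb{Z}$, which is elementarily equivalent
to $\mathbb{Z}$. By the Ax--Kochen--Ershov theorem, $k'$ is elementarily
equivalent to $k$. In each Hilbert scheme over $\mathbb{Q}$, the smooth
rationally connected subvarieties form a constructible set. So the existence
of rational points on all of them is a first order property, and it
passes from $k$ to $k'$. Over a henselian field, a smooth variety with
a rational point has a Zariski dense set of them.
\end{proof}

It remains to prove Theorem \ref{thm:main}. The set $X(k)$ is not empty,
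because $k$ is a $C_{1}$ field. Let $P_{1}\neq P_{2}$ be two points
of $X(k)$, and choose a $\PP_{k}^{3}$ containing them. If this space
lies in $X$, the line through $P_{1}$ and $P_{2}$ links them. Otherwise
it cuts $X$ along a cubic surface $\{F=0\}$, which may be singular.

The group $PGL_{4}$ is transitive on pairs of distinct points. Hence
a general cubic form $F'$ over $k$ vanishing at $P_{1}$ and $P_{2}$
satisfies $(\{F'=0\},P_{i})\in\Omega'$ for $i=1,2$. Since $\Omega'$
is open, the same holds for the surface
\[
S=\{F+sF'=0\}
\]
over $k(s)$. By Proposition \ref{prop:general}, $P_{1}$ and $P_{2}$
are $R$-equivalent on $S$ over the field $k'$ of Lemma \ref{lem:puiseux},
hence over $k((s^{1/m}))$ for some $m$. By Lemma \ref{lem:known}
c), they are $R$-equivalent on $\{F=0\}\subset X$.\qed

\begin{rem}
A) Over the fields of Theorem \ref{thm:main}, a del Pezzo surface of
degree at least $3$ becomes a cubic surface after blowing up general
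rational points. So it has exactly one $R$-equivalence class.\\
B) Our proof does not treat del Pezzo surfaces of degree $1$ or $2$,
fields of positive characteristic, or arbitrary $C_{1}$ fields.
\end{rem}

\end{document}
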